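\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\def\re{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\al{\alpha}
\def\eps{\varepsilon}
\def\pd{\partial}
\def\cF{\mathcal{F}}
\def\bY{{\bm Y}}
\def\bPsi{{\bm \Psi}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Sharp ellipticity thresholds]{Sharp ellipticity thresholds for the regularity of vector-valued minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact ellipticity ratio at which Hilbert's nineteenth problem for systems ceases to have a positive answer. In dimension $N\ge3$, all vector-valued minimizers of all integrals $\int F(Du)\,dx$ with $I\le D^2F\le KI$ are of class $C^1$ if and only if $(K-1)^2/K<6(N^2-1)/(N(N-2)^2)$. This goes beyond Koshelev's condition, which is optimal for linear systems. We also determine the optimal H\"older exponent of $u$ or $Du$ for all $N\ge2$ and $K>1$.
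\end{abstract}

\maketitle

\section{Introduction}

This paper is about minimizers of uniformly convex variational integrals, and about how their regularity depends on the ratio of the ellipticity constants.

Let $N\ge2$ and $M\ge1$ be integers and let $K>1$. We write $\cF_K$ for the class of $C^1$ functions $F:\re^{M\times N}\to\re$ such that $F(P)-\frac12|P|^2$ and $\frac K2|P|^2-F(P)$ are convex. For smooth $F$ this means $I\le D^2F\le KI$. A \emph{minimizer} on an open set $\Omega\subset\re^N$ is a map $u\in W^{1,2}_{\rm loc}(\Omega;\re^M)$ which minimizes $\int F(Du)\,dx$ under compactly supported perturbations. Equivalently, $u$ is a weak solution of
\begin{equation}\label{EL}
 \dv DF(Du)=0 .
\end{equation}
For smooth $F$, minimizers are smooth when $N=2$ (Morrey) or $M=1$ (De Giorgi, Nash); see \cite{Gi}. Ne\v cas \cite{Ne} discovered that they can be singular when $N$ and $M$ are large. On the other hand, \eqref{EL} is close to the Laplace equation when $K$ is close to $1$, and then there are no singularities. Thus for each $N\ge3$ there is a critical value of $K$, and the problem is to find it. The corresponding problem for linear systems was solved by Koshelev.

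\vspace{1em}\noindent
{\bf Theorem A.} (Koshelev \cite{Ko})
{\it Let $N\ge3$, and let $A(x)$ be a measurable field of symmetric operators on $\re^{M\times N}$ with eigenvalues in $[1,K]$. If
\begin{equation}\label{Kosh}
 \frac{(K-1)^2}{K}<\frac{4(N-1)}{(N-2)^2},
\end{equation}
then weak solutions of $\dv(A(x)Dv)=0$ are locally H\"older continuous. The right-hand side of \eqref{Kosh} cannot be increased.}
\vspace{1em}

The derivatives of a minimizer solve such a system, so \eqref{Kosh} implies that $Du$ is H\"older continuous. To our knowledge this is the best available condition in terms of $N$ and $K$ alone, and it was not known whether it is optimal for \eqref{EL}. The examples of De Giorgi's type \cite{DG} behind the last assertion of Theorem A have discontinuous coefficients and do not decide this. In the direction of singularities, the following is known.

\vspace{1em}\noindent
{\bf Theorem B.} (Hao-Leonardi-Ne\v cas \cite{HLN} for $N\ge5$, \v Sver\'ak-Yan \cite{SY1})
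{\it Let $N\ge3$. The map
\begin{equation}\label{SY}
 u(x)=\frac{x\otimes x}{|x|}-\frac{|x|}{N}I ,
\end{equation}
with values in the traceless symmetric matrices, is a minimizer for some $K$ and some smooth $F\in\cF_K$.}
\vspace{1em}

We close the gap between these two theorems. It turns out that \eqref{Kosh} is not optimal for minimizers in any dimension, and that \eqref{SY} is an extremal singularity.

\begin{theorem}\label{T1}
Let $N\ge3$ and define $K_N>1$ by
\begin{equation}\label{KN}
 \frac{(K_N-1)^2}{K_N}=\frac{6(N^2-1)}{N(N-2)^2}.
\end{equation}
\begin{enumerate}
\item[(i)] If $K<K_N$, there is $\beta=\beta(N,K)>0$ such that, for every $M$ and every $F\in\cF_K$, all minimizers belong to $C^{1,\beta}_{\rm loc}$. In particular they are smooth if $F$ is smooth.
\item[(ii)] Let $M=(N-1)(N+2)/2$. The map \eqref{SY}, which is not $C^1$, is a minimizer on $\re^N$ for some $F\in\cF_{K_N}$. For every $K>K_N$ it is a minimizer for some real-analytic $F\in\cF_K$.
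\end{enumerate}
\end{theorem}

For instance,
\[
 K_3=9+4\sqrt5\approx17.94,\qquad K_4\approx7.49,\qquad K_5=5,
\]
whereas \eqref{Kosh} stops at about $9.90$, $4.79$ and $3.49$. The same constant governs the Liouville property.

\begin{corollary}\label{C1}
Let $N\ge3$. All globally Lipschitz minimizers on $\re^N$, for all $M$ and all $F\in\cF_K$, are affine if and only if $K<K_N$.
\end{corollary}

The method also gives the threshold for every other H\"older class. We write $C^{1+\beta}$ for $C^{0,1+\beta}$ if $-1<\beta\le0$ and for $C^{1,\beta}$ if $0<\beta<1$. Put
\[
 I_N=\{\beta\in[-1,1):\beta>1-N/2\},\qquad \al_s=s(s+N-2).
\]
For $\beta\in I_N$ and $\theta>0$ let
\begin{equation}\label{ab}
 a=N-2+2\beta>0,\qquad b=2-(a+2)\theta,
\end{equation}
and define, with $[\,\cdot\,]_+$ denoting the positive part,
\begin{equation}\label{Enu}
\begin{split}
 E_1&=\frac{(N-1)b^2}{\theta(N+\beta)^2(2N+\theta\beta^2)},\\
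 E_\nu&=\frac{\al_\nu\,\big[a(\al_\nu-\al_1)-b\beta^2\big]_+^2}
 {(\al_\nu-\al_{1+\beta})^2(\al_{\nu-1}+\theta\beta^2)(\al_{\nu+1}+\theta\beta^2)}
 \qquad(\nu\ge2).
\end{split}
\end{equation}
We shall see that exactly one $\theta\in(0,\frac{2}{a+2})$ satisfies
\begin{equation}\label{balance}
 E_1=\max\{E_2,E_3\}.
\end{equation}
Call the common value $E_{N,\beta}$, and define $K_{N,\beta}>1$ by
\[
 \frac{(K_{N,\beta}-1)^2}{K_{N,\beta}}=\frac4{E_{N,\beta}} .
\]
For $N\ge3$ one has $K_{N,0}=K_N$.

\begin{theorem}\label{T2}
Let $N\ge2$ and $\beta\in I_N$.
\begin{enumerate}
\item[(i)] If $K<K_{N,\beta}$, there is $\beta'>\beta$ such that, for every $M$ and every $F\in\cF_K$, all minimizers belong to $C^{1+\beta'}_{\rm loc}$.
\item[(ii)] For some $M$ and some $F\in\cF_{K_{N,\beta}}$ there is a minimizer on $\re^N$, homogeneous of degree $1+\beta$, which is not $C^{1+\beta'}$ near $0$ for any $\beta'>\beta$. If $\beta\le0$ and $K>K_{N,\beta}$, the same map is a minimizer on the unit ball for a smooth $F\in\cF_K$.
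\end{enumerate}
\end{theorem}

\begin{corollary}\label{C2}
If $N\ge5$ and $K\ge K_{N,-1}$, there are discontinuous minimizers with $F\in\cF_K$. For all other $N\ge2$ and $K>1$, put
\[
 \beta_*=\sup\{\beta\in I_N:K<K_{N,\beta}\}.
\]
Then all minimizers with $F\in\cF_K$ belong to $C^{1+\beta}_{\rm loc}$ for every $\beta\in(-1,\beta_*)$, and some minimizer belongs to $C^{1+\beta}_{\rm loc}$ for no $\beta>\beta_*$.
\end{corollary}

\begin{remark}\rm
Sharpness refers to statements valid for all $M$. We do not determine the thresholds for a fixed small $M$, nor whether minimizers belong to the endpoint class $C^{1+\beta_*}$. The regularity assertions do not use the variational structure. They hold for every system of the form \eqref{Phi} below.
\end{remark}

Our main tool comes from Hamamoto and Takahashi \cite{HT}. Developing a method of Costin and Maz'ya \cite{CM}, they showed that a curl-free constraint improves the best constant in weighted inequalities of Hardy type. They computed the improvement by an Emden transformation, a Fourier transformation and an expansion in spherical harmonics, after which the constraint can be solved algebraically. Applying Theorem A to each $\pd_ju$ discards exactly such information, since the rows of $Du$ are curl-free and those of $DF(Du)$ are divergence-free. We keep both constraints. We also give the radial derivative an adjustable weight $\theta$, and we show that the worst modes of the resulting inequality are true minimizers.

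Several other ideas are borrowed. The iteration in Proposition \ref{P:reg} is Koshelev's \cite{Ko}. Equivariant maps whose flux is obtained by rescaling the irreducible parts of the gradient were used by \v Sver\'ak and Yan \cite{SY1,SY2}, who also found non-Lipschitz and unbounded minimizers. Here the rescaling is chosen optimally, and the integrand is constructed without loss of ellipticity by the convex interpolation argument of \cite{THG}. Singular minimizers with $N=3$ and $M=2$ are due to Mooney and Savin \cite{MS}. Other quantitative results for autonomous systems can be found in \cite{KM,DV}. For planar equations, compatibility conditions between derivatives were used to improve H\"older exponents by Baernstein and Kovalev \cite{BK} and, with sharp results for autonomous Beltrami equations, by Huang and Zhu \cite{HZ}.

Section 2 reduces regularity to a bound for an explicit multiplier and attaches a test map to each mode. Theorem \ref{T1} is proved in \S3 and Theorem \ref{T2} in \S4, each with its corollary. Two auxiliary lemmas are left to the Appendix.

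\section{Preparation: Hamamoto-Takahashi's setting}

Let $F\in\cF_K$ and $\Phi(P)=P-\frac2{K+1}DF(P)$. Then \eqref{EL} becomes
\begin{equation}\label{Phi}
 \Delta u=\dv\Phi(Du),\qquad |\Phi(P)-\Phi(Q)|\le k|P-Q|,\qquad k=\frac{K-1}{K+1}.
\end{equation}
For $E>0$ we have
\begin{equation}\label{kK}
 k^2(1+E)<1\iff \frac{(K-1)^2}{K}<\frac4E ,
\end{equation}
and likewise with equalities. In this section $\beta\in I_N$ and $\theta>0$ are arbitrary, and $a,b$ are given by \eqref{ab}.

\subsection*{Gradient and divergence in polar coordinates}

Write $x=\rho\sigma$ with $\rho=|x|$, and give $\Sp^{N-1}$ its normalized measure. Let $Y$ run through a real orthonormal basis of spherical harmonics. If $Y$ has degree $\nu$, put
\[
 \mu=\nu+N-2,\qquad S=\nu+\mu,
\]
so that $\al_\nu=\nu\mu$ and $\al_{\nu\pm1}=(\nu\pm1)(\mu\pm1)$. For $\nu\ge1$ define
\[
 \Psi^-=\frac{\nu Y\sigma+\nabla_\sigma Y}{\sqrt{\nu S}},\qquad
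 \Psi^+=\frac{\mu Y\sigma-\nabla_\sigma Y}{\sqrt{\mu S}} .
\]
For $\nu=0$ we use only $\Psi^+=Y\sigma$. These fields form an orthonormal system in $L^2(\Sp^{N-1})^N$. For $\nu\ge1$ they are multiples of the restrictions of the harmonic fields $\nabla(\rho^\nu Y)$ and $\nabla(\rho^{-\mu}Y)$. Hence, with $\Delta_\sigma$ acting on Cartesian components,
\begin{equation}\label{eig}
 -\Delta_\sigma\Psi^\pm=\al_{\nu\pm1}\Psi^\pm ,
\end{equation}
which is also true for $\Psi^+$ when $\nu=0$. For $z=\beta+i\tau$ with $\tau\in\re$, put
\[
 p=z+1+\mu,\qquad q=z+1-\nu,\qquad w_\pm=\al_{\nu\pm1}+\theta|z|^2 .
\]
Then $\Delta(\rho^{1+z}Y)=pq\,\rho^{z-1}Y$, and for $\nu\ge1$
\begin{align}
 \rho^{-z}\nabla(\rho^{1+z}Y)=(1+z)Y\sigma+\nabla_\sigma Y&=\sqrt{\nu/S}\;p\,\Psi^-+\sqrt{\mu/S}\;q\,\Psi^+,\label{grad}\\
 (z+N-1)Y\sigma-\nabla_\sigma Y&=\sqrt{\nu/S}\;q\,\Psi^-+\sqrt{\mu/S}\;p\,\Psi^+.\label{div}
\end{align}
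For $\nu=0$ the right-hand sides are $q\Psi^+$ and $p\Psi^+$. If $W=W(\sigma)$ is a vector field, an integration by parts on the sphere shows that the $Y$-coefficient of $\rho^{1-z}\dv(\rho^zW)$ is the integral of $W$ against the field \eqref{div}.

\subsection*{A weighted inequality for curl-free fields}

For $\nu\ge1$ and $q\ne0$ define
\begin{equation}\label{e}
 X=\frac{|p|^2w_-}{|q|^2w_+},\qquad e(\nu,\tau)=\frac{\nu\mu}{S^2}\,\frac{(X-1)^2}{X}.
\end{equation}
For $\beta\ne0$ let $e^*(\beta,\theta)=\sup_{\nu\ge1,\,\tau\in\re}e(\nu,\tau)$. We use the norms
\[
 \|h\|^2=\int_{\re^N}|h|^2\frac{dx}{|x|^{a}},\qquad
 \|DV\|_\theta^2=\int_{\re^N}\Big(\theta|\pd_\rho V|^2+\frac{|\nabla_\sigma V|^2}{\rho^2}\Big)\frac{dx}{|x|^{a}} .
\]

\begin{lemma}\label{L:weighted}
Let $\beta\in I_N\setminus\{-1,0\}$. For $v\in C_c^\infty(\re^N;\re^M)$ and $G\in C_c^\infty(\re^N;\re^{M\times N})$,
\[
 \|D^2v\|_\theta\le\sqrt{1+e^*(\beta,\theta)}\;\|DG\|_\theta+C(N,\beta,\theta)\,\|\Delta v-\dv G\| .
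\]
\end{lemma}

\begin{proof}
By Minkowski's inequality it suffices to treat $M=1$. Let $h=\Delta v-\dv G$. Subtract $v(0)$ from $v$. If $\beta>0$, also subtract $\nabla v(0)\cdot x$ from $v$ and $G(0)$ from $G$. This does not change $D^2v$, $DG$ or $h$. In the variable $t=\log\rho$, the functions
\[
 \rho^{-1-\beta}v,\qquad W=\rho^{-\beta}G,\qquad \rho^{1-\beta}h
\]
and their derivatives now decay exponentially as $t\to\pm\infty$. Take their Fourier transforms in $t$, so that $\pd_t+\beta$ becomes $z$. Let $f(\tau)$, $g_\pm(\tau)$ and $h_Y(\tau)$ be the coefficients of the three transforms along $Y$, $\Psi^\pm$ and $Y$ respectively.

We omit the common factor $|\Sp^{N-1}|$ from the squared norms. By the choice of $a$ we have $\|h\|^2=\sum_Y\int|h_Y|^2d\tau$. By \eqref{eig} and Bessel's inequality,
\[
 \|DG\|_\theta^2=\iint\big(\theta|(\pd_t+\beta)W|^2+|\nabla_\sigma W|^2\big)dt\,d\sigma
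 \ge\sum_Y\int\big(w_-|g_-|^2+w_+|g_+|^2\big)d\tau ,
\]
where the term with $g_-$ is absent for $\nu=0$. By \eqref{grad},
\[
 \|D^2v\|_\theta^2=\sum_Y\int L\,|f|^2d\tau,\qquad L=\frac{\nu|p|^2w_-+\mu|q|^2w_+}{S},
\]
with $L=|q|^2w_+$ for $\nu=0$.

Let $\nu\ge1$. By \eqref{div}, the identity $\Delta v=\dv G+h$ reads
\[
 pqf=\sqrt{\nu/S}\;qg_-+\sqrt{\mu/S}\;pg_++h_Y .
\]
Moreover
\[
 \frac{L}{|pq|^2}\Big(\frac{\nu|q|^2}{Sw_-}+\frac{\mu|p|^2}{Sw_+}\Big)
 =\frac{\nu^2+\mu^2+\nu\mu(X+X^{-1})}{S^2}=1+e(\nu,\tau).
\]
The Cauchy-Schwarz inequality therefore gives
\[
 \sqrt L\,|f|\le\sqrt{1+e(\nu,\tau)}\,\big(w_-|g_-|^2+w_+|g_+|^2\big)^{1/2}+\frac{\sqrt L}{|pq|}|h_Y| .
\]
For $\nu=0$ we have $pqf=pg_++h_Y$, and the same bound holds with $e=0$. Finally, $L/|pq|^2$ is bounded uniformly in $\nu$ and $\tau$, because $w_+/|p|^2$ and, for $\nu\ge1$, $w_-/|q|^2$ are bounded. Taking the $L^2$ norm over $Y$ and $\tau$ proves the lemma.
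\end{proof}

\subsection*{From the multiplier to regularity}

\begin{proposition}\label{P:reg}
Let $\beta\in I_N\setminus\{-1,0\}$, and suppose that $k^2(1+e^*(\beta,\theta))<1$ for some $\theta>0$. Then every weak solution of \eqref{Phi} belongs to $C^{1+\beta}_{\rm loc}$. For concentric balls $B_r\subset B_{R/2}$ with $B_R\Subset\Omega$, it satisfies
\begin{equation}\label{Morrey}
 \int_{B_r}|D^2u|^2dx\le C(N,\beta,\theta,k)\Big(\frac rR\Big)^{N-2+2\beta}\frac1{R^2}\int_{B_R}|Du|^2dx .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $B_R$ is the unit ball $B_1$, that $u$ has mean zero on $B_1$, and that $\Phi(0)=0$. Choose smooth $k$-Lipschitz maps $\Phi_j$ converging uniformly to $\Phi$. Put $u_0=0$, and let $u_{j+1}\in u+W^{1,2}_0(B_1)$ solve
\[
 \Delta u_{j+1}=\dv G_j,\qquad G_j=\Phi_j(Du_j).
\]
By induction each $u_j$ is smooth in $B_1$. Since
\[
 \|D(u_{j+1}-u)\|_{L^2}\le\|G_j-\Phi(Du)\|_{L^2}\le k\|D(u_j-u)\|_{L^2}+o(1),
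\]
we have $u_j\to u$ in $W^{1,2}(B_1)$.

Fix $\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$, and let $J_j=\|\eta D^2u_j\|_\theta$. This is finite because $a<N$. For every direction $\xi$ we have $|\pd_\xi G_j|\le k|\pd_\xi Du_j|$ pointwise, so $\|\eta DG_j\|_\theta\le kJ_j$. Apply Lemma \ref{L:weighted} to $\eta u_{j+1}$ and $\eta G_j$. The terms containing a derivative of $\eta$ vanish on $B_{1/2}$ and involve only $u_{j+1}$, $Du_{j+1}$ and $G_j$. Hence
\[
 J_{j+1}\le k\sqrt{1+e^*(\beta,\theta)}\,J_j+C\|Du\|_{L^2(B_1)}+o(1).
\]
It follows that $\limsup J_j\le C\|Du\|_{L^2(B_1)}$. As $|x|^{-a}\ge r^{-a}$ on $B_r$, weak lower semicontinuity gives \eqref{Morrey}.

If $\beta>0$, then \eqref{Morrey} and Morrey's lemma give $Du\in C^{0,\beta}_{\rm loc}$. If $\beta<0$, Poincar\'e's inequality puts $Du$ locally in the Campanato space $\mathcal L^{2,N+2\beta}$. This coincides with the Morrey space of the same exponents, and Morrey's lemma gives $u\in C^{0,1+\beta}_{\rm loc}$; see \cite[Chapter III]{Gi}.
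\end{proof}

\subsection*{Test maps}

From here to the end of the section we take $\tau=0$. Let $\nu\ge1$ with $\nu\ne1+\beta$, so that $pq\ne0$. Let $Y_1,\dots,Y_n$ be the basis elements of degree $\nu$. Put $\bY_\nu=n^{-1/2}(Y_1,\dots,Y_n)$, and let $\bPsi^\pm$ be the $n\times N$ matrix with rows $n^{-1/2}\Psi_i^\pm$. These fields are equivariant under the natural orthogonal actions of $O(N)$. So the inner product of two of the matrices, evaluated at $\sigma$ and $\sigma'$, depends only on $\xi=\sigma\cdot\sigma'$. By \eqref{eig} and the normalization,
\begin{equation}\label{zonal}
 \bPsi^\pm(\sigma):\bPsi^\pm(\sigma')=Z_{\nu\pm1}(\xi),\qquad \bPsi^-(\sigma):\bPsi^+(\sigma')=0,
\end{equation}
where $Z_j$ is the zonal harmonic of degree $j$ with $Z_j(1)=1$. We shall need $Z_0=1$, $Z_1=\xi$ and
\begin{equation}\label{Z}
\begin{gathered}
 1-Z_2=\frac{N(1-\xi^2)}{N-1},\qquad Z_1-Z_3=\frac{(N+2)\xi(1-\xi^2)}{N-1},\\
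 Z_2-Z_4=\frac{(N+4)(1-\xi^2)\big((N+2)\xi^2-1\big)}{N^2-1}.
\end{gathered}
\end{equation}
With $m_-=S/(\nu+\mu X)$ and $m_+=Xm_-$, define
\[
 U_\nu=\rho^{1+\beta}\bY_\nu,\qquad
 \Gamma_\nu=\rho^\beta\Big(m_-\sqrt{\nu/S}\;p\,\bPsi^-+m_+\sqrt{\mu/S}\;q\,\bPsi^+\Big).
\]
By \eqref{grad}, $DU_\nu$ is given by the formula for $\Gamma_\nu$ with $m_\pm$ replaced by $1$.

\begin{lemma}\label{L:test}
We have $\Delta U_\nu=\dv\Gamma_\nu$ weakly in $\re^N$. Let $k^2=1/(1+e(\nu,0))$. For $x,x'\ne0$ put $s=|x|^\beta$, $s'=|x'|^\beta$ and $\xi=x\cdot x'/(|x||x'|)$. Then
\begin{multline*}
 k^2|DU_\nu(x)-DU_\nu(x')|^2-|\Gamma_\nu(x)-\Gamma_\nu(x')|^2\\
 =c_\nu\Big\{S(s-s')^2+ss'\big(w_+(1-Z_{\nu-1})-w_-(1-Z_{\nu+1})\big)\Big\},
\end{multline*}
where the constant $c_\nu$ has the sign of $X-1$.
\end{lemma}

\begin{proof}
Away from $0$ the equation follows from \eqref{div} and $\nu m_-+\mu m_+=S$. It extends across $0$ because both fields are $O(\rho^\beta)$ with $\beta>1-N$.

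By \eqref{e}, $k^2=S^2X/\big((\nu+\mu X)(\nu X+\mu)\big)$. Hence
\[
 k^2-m_-^2=\kappa\mu,\qquad k^2-m_+^2=-\kappa\nu X,\qquad
 \kappa=\frac{S^2(X^2-1)}{(\nu+\mu X)^2(\nu X+\mu)} .
\]
By \eqref{zonal} and $Xq^2=p^2w_-/w_+$, the left-hand side of the claimed identity equals
\[
 \frac{\kappa\nu\mu p^2}{Sw_+}\Big(w_+\big(s^2+s'^2-2ss'Z_{\nu-1}\big)-w_-\big(s^2+s'^2-2ss'Z_{\nu+1}\big)\Big).
\]
Since $w_+-w_-=2S$, the identity holds with $c_\nu=2\kappa\nu\mu p^2/(Sw_+)$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $N\ge3$ and
\[
 E=\frac{2N(N-2)^2}{3(N^2-1)},
\]
so that the right-hand side of \eqref{KN} is $4/E$. In this section $\theta=1$.

\subsection*{Calculation of an upper bound}

For $\theta=1$ we have $|p|^2-w_+=a(\mu+1)$ and $w_--|q|^2=a(\nu-1)$. Thus
\[
 X=\Big(1+\frac{a(\mu+1)}{w_+}\Big)\Big(1+\frac{a(\nu-1)}{|q|^2}\Big)\ge1 .
\]
Let $0<\beta<1$. Since $w_+\ge(\nu+1)(\mu+1)$ and $|q|\ge(1-\beta)(\nu-1)$, we obtain for all $\tau$
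\[
 X\le1+\frac a2\quad(\nu=1),\qquad
 X\le\Big(1+\frac a{\nu+1}\Big)\Big(1+\frac a{(1-\beta)^2(\nu-1)}\Big)\quad(\nu\ge2).
\]
As $\beta\searrow0$, these bounds tend to $N/2$ and $(\mu^2-1)/(\nu^2-1)$, uniformly in $\nu$. The function $(X-1)^2/X$ is increasing and $1$-Lipschitz on $[1,\infty)$. Therefore
\[
 \limsup_{\beta\searrow0}e^*(\beta,1)\le
 \max\Big\{\frac{(N-1)(N-2)^2}{2N^3},\ \sup_{\nu\ge2}\frac{(N-2)^2}{(\nu-\nu^{-1})(\mu-\mu^{-1})}\Big\}=E ,
\]
the largest value being attained at $\nu=2$. If $K<K_N$, then \eqref{kK} shows that Proposition \ref{P:reg} applies with some $\beta=\beta(N,K)>0$. Higher regularity for smooth $F$ follows from Schauder theory. This proves (i).

\subsection*{Optimality for $K_N$}

Take $\beta=0$, $\tau=0$ and $\nu=2$. Then $X=(N^2-1)/3>1$ and $e(2,0)=E$. Let $k^2=1/(1+E)$. In Lemma \ref{L:test} we have $s=s'=1$, and by \eqref{Z}
\[
 \al_3(1-Z_1)-\al_1(1-Z_3)=(N+2)(1-\xi)^2(2+\xi)\ge0 .
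\]
Hence $|\Gamma_2(x)-\Gamma_2(x')|\le k|DU_2(x)-DU_2(x')|$ for all $x,x'\ne0$. In a suitable orthonormal basis of the traceless symmetric matrices, \eqref{SY} is a constant multiple of $U_2$. Since $(1+k)/(1-k)=K_N$, assertion (ii) follows from Lemma \ref{L:integrand} in the Appendix.
\qed

\begin{proof}[Proof of Corollary \ref{C1}]
If $K<K_N$ and $Du$ is bounded, the right-hand side of \eqref{Morrey} is $O(R^{-2\beta})$ as $R\to\infty$, so $D^2u=0$. If $K\ge K_N$, the map \eqref{SY} is a counterexample.
\end{proof}

\section{Proof of Theorem \ref{T2}}

When $\beta\ne0$ the test maps have gradients that vary along rays, and $\theta$ has to be tuned. We first rewrite the multiplier. We have
\[
 |p|^2-|q|^2=S(a+2),\qquad w_+-w_-=2S,\qquad |q|^2=|z|^2-(\nu-1)(2\beta-\nu+1),
\]
and $(\nu-1)(\mu+1)=\al_\nu-\al_1$. These identities give
\begin{equation}\label{bracket}
 |p|^2w_--|q|^2w_+=S\big((a+2)w_--2|q|^2\big)=S\big(a(\al_\nu-\al_1)-b|z|^2\big).
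\end{equation}
Consequently
\begin{equation}\label{e2}
 e(\nu,\tau)=\frac{\al_\nu\big(a(\al_\nu-\al_1)-b|z|^2\big)^2}{|p|^2|q|^2w_-w_+}.
\end{equation}

At $\tau=0$ we have $pq=\al_{1+\beta}-\al_\nu$. So for $\nu\ge2$, the number $E_\nu$ equals $e(\nu,0)$ if $X\ge1$, and it vanishes otherwise. As $X$ is nondecreasing in $\theta$, so is $E_\nu$, and $E_\nu>0$ at $\theta=\frac2{a+2}$. On the other hand, $E_1$ decreases strictly from $+\infty$ to $0$ on $(0,\frac2{a+2})$. Hence \eqref{balance} has a unique solution $\theta$ in this interval. By strict monotonicity, $\theta$ and $E_{N,\beta}>0$ depend continuously on $\beta\in I_N$.

From now on $\theta$ is this solution and $T=\theta\beta^2$. Note that $0<b<2$ and $0\le T<1$.

\subsection*{Calculation of an upper bound}

We claim that
\begin{equation}\label{claim}
 e^*(\beta,\theta)\le E_{N,\beta}\qquad(\beta\in I_N,\ \beta\ne0).
\end{equation}
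For $\nu=1$, formula \eqref{e2} becomes
\[
 e(1,\tau)=\frac{(N-1)b^2}{\theta|z+N|^2(2N+\theta|z|^2)}\le e(1,0)=E_1 .
\]

Next let $\nu\ge2$ and $b|z|^2\le a(\al_\nu-\al_1)$. Replacing $\tau$ by $0$ does not decrease the numerator of \eqref{e2} and does not increase its denominator. Thus $e(\nu,\tau)\le E_\nu$, and $E_\nu\le E_{N,\beta}$ by Lemma \ref{L:modes} in the Appendix.

Finally let $\nu\ge2$ and $\delta:=b|z|^2-a(\al_\nu-\al_1)>0$. Clearly $\delta\le b|z|^2$. Since $2\beta\le a$, we also have
\[
 b(|z|^2-|q|^2)\le2a(\nu-1)\le a(\al_\nu-\al_1),
\]
which means $\delta\le b|q|^2$. Furthermore $\al_{\nu-1}+\al_{\nu+1}\ge2\al_\nu$ and $\al_{\nu-1}\al_{\nu+1}=(\nu^2-1)(\mu^2-1)\ge\frac9{16}\al_\nu^2$, so that
\[
 w_-w_+\ge\theta|z|^2\big(\sqrt{\al_{\nu-1}}+\sqrt{\al_{\nu+1}}\big)^2\ge\tfrac72\,\theta|z|^2\al_\nu .
\]
Using $\delta^2\le b^2|z|^2|q|^2$ and $|p|\ge N+1+\beta$ in \eqref{e2}, we obtain
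\[
 e(\nu,\tau)\le\frac{2b^2}{7\theta(N+1+\beta)^2}
 \le\frac{2(2N+1)}{7(N-1)}\Big(\frac{N+\beta}{N+1+\beta}\Big)^2E_1\le E_1 .
\]
Indeed, the first factor in front of $E_1$ is at most $1$ for $N\ge3$, and for $N=2$ the product of the two factors is at most $\frac{10}7\cdot\frac9{16}$. This proves \eqref{claim}.

Now let $\beta\in I_N$ and $K<K_{N,\beta}$. By continuity there is $\beta'\in(\beta,1)$ with $\beta'\neq0$ and $K<K_{N,\beta'}$. By \eqref{claim} and \eqref{kK}, Proposition \ref{P:reg} applies with the exponent $\beta'$. This proves (i).

\subsection*{Optimality for $K_{N,\beta}$}

If $\beta=0$, then $E_\nu=(N-2)^2\al_\nu/(\al_{\nu-1}\al_{\nu+1})$ for $\nu\ge2$. So $K_{N,0}=K_N$, and (ii) was proved in \S3.

Let $\beta\ne0$. Choose $\nu\in\{2,3\}$ with $E_\nu=E_1=E_{N,\beta}$, and put $k^2=1/(1+E_{N,\beta})$. Lemma \ref{L:test} applies to both modes $1$ and $\nu$ with this same $k$. By \eqref{bracket} we have $c_1<0<c_\nu$. By \eqref{Z}, the expression in braces for the mode $1$ is
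\[
 N\Big((s-s')^2-ss'\,\frac{T(1-\xi^2)}{N-1}\Big).
\]
In what follows $S$ and $w_\pm$ refer to the mode $\nu$. Define
\[
 u=(\eps U_1,U_\nu),\qquad G=(\eps\Gamma_1,\Gamma_\nu),\qquad \eps^2=\frac{Sc_\nu}{N|c_1|}.
\]
With this choice the terms containing $(s-s')^2$ cancel, and
\begin{gather*}
 k^2|Du(x)-Du(x')|^2-|G(x)-G(x')|^2=c_\nu\,ss'\,\Theta_\nu(\xi),\\
 \Theta_\nu=w_+(1-Z_{\nu-1})-w_-(1-Z_{\nu+1})+\frac{ST(1-\xi^2)}{N-1}.
\end{gather*}
Inserting \eqref{Z}, we find
\begin{align*}
 \Theta_2&=(N+2)(1-\xi)^2\Big(2+\xi+\frac{T(1+\xi)}{N-1}\Big),\\
 \Theta_3&=\frac{(N+2)(N+4)(2N+T)}{N^2-1}\,(1-\xi^2)^2 .
\end{align*}
Both are nonnegative on $[-1,1]$, so Lemma \ref{L:integrand} provides the required integrands. The maps $u$ and $Du$ are nonconstant and homogeneous of degrees $1+\beta$ and $\beta$. Hence $u$ is not $C^{1+\beta'}$ near $0$ for any $\beta'>\beta$, and it is discontinuous if $\beta=-1$. This proves (ii).
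\qed

\begin{proof}[Proof of Corollary \ref{C2}]
The first assertion is the case $\beta=-1$ of the construction above. By \eqref{Enu}, $E_2\to\infty$ as $\beta\nearrow1$, so $K_{N,\beta}\to1$. If $N\le4$, then $E_2,E_3=O(a^2)$ as $\beta\searrow1-N/2$, so $K_{N,\beta}\to\infty$. Thus in all the remaining cases $\beta_*$ is a point of $I_N$, and $K_{N,\beta_*}=K$ by continuity. Apply Theorem \ref{T2}(i) along a sequence $\beta\nearrow\beta_*$ with $K<K_{N,\beta}$, and Theorem \ref{T2}(ii) at $\beta_*$.
\end{proof}

\section{Appendix}

We first turn the test maps into minimizers.

\begin{lemma}\label{L:integrand}
Let $\beta\in I_N$ and $0<k<1$. Let $u$ consist of finitely many blocks, each a nonzero multiple of a test map $U_\nu$, and let $G$ consist of the same multiples of the fields $\Gamma_\nu$. Assume that
\[
 |G(x)-G(x')|\le k|Du(x)-Du(x')|\qquad(x,x'\ne0),
\]
and put $K_0=(1+k)/(1-k)$. Then $u$ is a minimizer on $\re^N$ for some $F\in\cF_{K_0}$. For each $K>K_0$, it is a minimizer on $\re^N$ for a real-analytic $F\in\cF_K$ if $\beta=0$, and on the unit ball for a smooth $F\in\cF_K$ if $\beta<0$.
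\end{lemma}

\begin{proof}
\emph{Step 1: the critical ratio.} Put $g=kDu-G$ and $y=(kDu+G)/(2k)$. The hypothesis says that $(g(x)-g(x')):(y(x)-y(x'))\ge0$. By \eqref{zonal}, $g(x):y(x')$ is symmetric in $x$ and $x'$. Hence
\[
 g(x):y(x')-\tfrac12\,g(x):y(x)\le\tfrac12\,g(x'):y(x'),
\]
with equality for $x=x'$. Consequently
\[
 \varphi(Q)=\sup_{x\ne0}\big\{g(x):Q-\tfrac12\,g(x):y(x)\big\}
\]
is a proper, lower semicontinuous convex function with $g(x)\in\pd\varphi(y(x))$. Its Moreau envelope
\[
 H(P)=\min_Q\big\{\varphi(Q)+k|P-Q|^2\big\}
\]
is convex and has a $2k$-Lipschitz gradient. Since $2k(Du-y)=g$, the minimum for $P=Du(x)$ is attained at $Q=y(x)$, and $DH(Du)=g$. The function
\[
 F(P)=\tfrac12|P|^2+\frac{H(P)}{1-k}
\]
therefore belongs to $\cF_{K_0}$. The field $DF(Du)=(Du-G)/(1-k)$ is divergence-free by Lemma \ref{L:test}, so $u$ is a minimizer.

By construction $F$ is invariant under the action of $O(N)$ on $\re^{M\times N}$. If $\beta\ne0$, dilations of $x$ multiply $(g,y)$ by arbitrary positive factors, so $F$ is also positively homogeneous of degree $2$.

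\emph{Step 2: smoothing.} If $\beta=0$, let $F_\delta$ be the convolution of $F$ with a centered isotropic Gaussian of variance $\delta$. It is real-analytic. If $\beta<0$, let
\[
 F_\delta(P)=\int_{SO(MN)}F(OP)\,\chi_\delta(O)\,dO,
\]
where $\chi_\delta$ is a smooth probability density that depends only on $|O-I|$ and vanishes for $|O-I|\ge\delta$. This function is homogeneous of degree $2$. It is smooth away from $0$, because $SO(MN)$ acts transitively on spheres. In both cases $F_\delta\in\cF_{K_0}$ is $O(N)$-invariant, and $DF_\delta\to DF$ locally uniformly as $\delta\to0$.

Since $|Du|=c|x|^\beta$ with $c>0$, the field $DF_\delta(Du)$ is smooth on $\re^N\setminus\{0\}$. It is also equivariant and homogeneous of degree $\beta$. The spherical harmonics of degree $\nu$ fixed by the stabilizer of a point form a line. So each block of $\dv DF_\delta(Du)$ equals $\gamma\rho^{\beta-1}\bY_\nu$ with a constant $\gamma$. These constants tend to $0$ with $\delta$, by convergence in the sense of distributions. The corresponding block of $\Delta u$ is a nonzero multiple of $\rho^{\beta-1}\bY_\nu$, as $pq\ne0$. Writing $P^{(j)}$ for the blocks of $P$, we can thus choose numbers $\eps_j$, tending to $0$ with $\delta$, such that $u$ solves \eqref{EL} for
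\[
 \widetilde F(P)=F_\delta(P)+\sum_j\eps_j|P^{(j)}|^2 .
\]
The equation extends across $x=0$ as in Lemma \ref{L:test}.

If $\beta<0$, it remains to smooth $\widetilde F$ at $P=0$. On the unit ball $|Du|\ge c$. Take a cutoff $0\le\zeta\le1$ that equals $1$ near $0$ and is supported in $\{|P|<c\}$. Replace $\widetilde F$ by $(1-\zeta)\widetilde F+\zeta\widetilde F_r$, where $\widetilde F_r$ is the mollification at scale $r$. This does not affect the equation on the unit ball. Since $\widetilde F_r\to\widetilde F$ in $C^1_{\rm loc}$, the Hessian bounds change by $o(1)$ as $r\to0$.

In either case the bounds on the Hessian are as close to $1$ and $K_0$ as we wish. A constant multiple of the resulting function belongs to $\cF_K$.
\end{proof}

The last lemma shows that the modes $\nu\ge4$ play no role.

\begin{lemma}\label{L:modes}
Let $\beta\in I_N$ and let $\theta$ be the solution of \eqref{balance}. Then $E_\nu\le\max\{E_2,E_3\}$ for all $\nu\ge2$.
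\end{lemma}

\begin{proof}
Put $T=\theta\beta^2<1$, $\ell=b\beta^2/a$, $d=-\beta(N+\beta)$ and
\[
 \Pi(\al)=\al^2-2(1-T)\al+(1+T)^2-(N-2)^2 .
\]
Then $(\al_{\nu-1}+T)(\al_{\nu+1}+T)=\Pi(\al_\nu)$, and $E_\nu=a^2\psi(\al_\nu)$ with
\[
 \psi(\al)=\Big(\frac{[\al-\al_1-\ell]_+}{\al-\al_1+d}\Big)^2\frac{\al}{\Pi(\al)} .
\]
For $\al\ge\al_2=2N$ we have
\[
 \al\Pi'-\Pi=\al^2-(1+T)^2+(N-2)^2>0,
\]
so $\al/\Pi(\al)$ is positive and decreasing there.

If $\beta\ge0$, then $b\le N+\beta$ and $\beta\le a$ give $\ell+d\le0$. Both factors of $\psi$ are then nonincreasing for $\al\ge\al_2$, and $E_\nu\le E_2$.

Let $\beta<0$, so that $N\ge3$ and $0<d\le N-1$. We claim that $\ell\le2$. For $N\ge5$ this follows from $a\ge1$ and $b<2$. For $N=3,4$ we use \eqref{balance}:
\[
 \frac{(N-1)\ell^2}{Td^2(2N+T)}=\frac{E_1}{a^2}=\frac{\max\{E_2,E_3\}}{a^2}
 \le\frac{\al_2}{\Pi(\al_2)}=\frac{2N}{(N-1+T)(3N+3+T)} .
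\]
Since $T<1$, it follows that
\[
 \ell^2\le2N(N-1)\,\frac{T}{N-1+T}\cdot\frac{2N+T}{3N+3+T}\le\frac{2(N-1)(2N+1)}{3N+4}<4 ,
\]
which proves the claim.

Now let $\al\ge\al_3=3N+3$. Then $\al-\al_1-\ell\ge2N+2$, and
\[
 \frac{\psi'}{\psi}=\frac{2}{\al-\al_1-\ell}\cdot\frac{\ell+d}{\al-\al_1+d}-\frac{\al\Pi'-\Pi}{\al\Pi}.
\]
The quotient $(\ell+d)/(\al-\al_1+d)$ increases with $d$, so it is at most $(N+1)/\al$. Hence the first term is at most $1/\al$. The subtracted term is at least $1/\al$ exactly when
\[
 (1-T)\al+(N-2)^2\ge(1+T)^2 .
\]
This is clear for $N\ge4$, and for $N=3$ it follows from $T\le\beta^2<1/4$. Thus $\psi$ is nonincreasing on $[\al_3,\infty)$, and $E_\nu\le E_3$ for all $\nu\ge3$.
\end{proof}

\end{document}
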